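# Hypergeometric covers, gamma values and algebraic cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The determinant of the cohomology of a cyclic cover has the periods of a Fermat variety, and the Hodge conjecture predicts that an algebraic cycle is responsible. Schoen found such cycles for curves. We construct them in every dimension, for non-resonant rank one twists of hypergeometric families. We deduce the Hodge conjecture for all powers of the very general member of many of these families, including some that are not of abelian type, and a rank one case of the Tate conjecture in arbitrary codimension. The cycles come from factoring periodic difference operators.

## 1. Introduction

Gross and Deligne [Gr] predicted that a geometric Hodge structure with multiplication by an abelian field has periods that are products of gamma values. For the determinant of the cohomology of a variety with an automorphism of finite order, Fresán [Fr] proved this in alternating form. His proof followed work of Maillot and Rössler [MR] and used the product formula of Saito and Terasoma [ST].

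The Hodge conjecture asks for more, namely that such identities be induced by algebraic cycles. Fresán points out that the Hodge classes involved are not known to be algebraic. Schoen [Sc] had constructed the cycles for curves. The recent work of Kahn and Otsubo [KO], and the proof of the Hodge conjecture for CM abelian varieties [OAI, Mi], concern motives of abelian type. They do not apply to a CM class on a power of an arbitrary variety.

We construct the cycles for an infinite collection of families in each dimension. We do not treat all varieties with an automorphism. The Gross–Deligne conjecture in general, and the separation of degrees in [Fr], remain open.

### 1.1. Schoen's cycle

Let $\Phi=\prod_{l=0}^N(x-a_l)^{s_l}$, where the $s_l$ are rational and neither they nor their sum are integers. The twisted cohomology of the punctured line has dimension $N$. Send $(x_1,\dots,x_N)$ to the polynomial $P=\prod(x-x_i)$. Up to a constant, $\prod\Phi(x_i)=\prod P(a_l)^{s_l}$, and the values $P(a_l)$ satisfy a single affine relation. So the $N$-th power of the curve maps to a quotient of a Fermat hypersurface. The graph of this map explains the gamma values in the determinant of periods. The same use of symmetric powers underlies Deligne's approach to epsilon factors, see [OR].

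In higher dimension symmetric powers have no such linear structure. We use a different quotient of the $N$-th power. A point of our variety is a periodic difference operator of order one, and $N$ points are sent to the product of their operators.

These operators are the whirls of Lam and Pylyavskyy [LP]. Their products can be viewed as Hecke modifications. The way we discard loci by torus actions is borrowed from the theory of rigid automorphic data [HNY, KY], and §4.3 is a geometric form of Kondo's matrix Gauss sums [Ko]. No result of these four papers is needed.

### 1.2. Plan

Section 2 states the theorems. Section 3 collects facts on twisted cohomology and monodromy. Section 4 contains the construction. Theorem A is proved in Section 5, and Theorems B and C in Section 6.

### 1.3. Conventions

- Varieties are over $\mathbb C$ unless stated otherwise. We write $e(s)=\exp(2\pi is)$.
- A *twist* on a variety $V$ is a formal product $\Phi=\prod f_a^{s_a}$ of units, with $s_a\in\mathbb C$. We write $H^*(V,\Phi)$ for the cohomology of the associated rank one local system. Constant factors do not affect it.
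- If all $s_a$ lie in $\frac1d\mathbb Z$, this is an eigenspace in the cohomology of the étale cover $w^d=\Phi^d$. For $V$ smooth, a class is *algebraic* if it is a $\mathbb C$-linear combination of cycle classes on this cover.
- Algebraic classes are preserved by pull-backs, products and Gysin maps. An algebraic class on an open subset extends to an algebraic class, by taking closures.
- For $H$ of dimension $N$, $\det H\subset H^{\otimes N}$ is the line of antisymmetric tensors.

## 2. Main results

### 2.1. Hypergeometric covers

Fix integers $n,m\ge1$ and distinct points $c_1,\dots,c_m\in\mathbb C\setminus\{0,1\}$. Choose exponents $\alpha_i,\beta_i$ for $i\in\mathbb Z/n$, and $\gamma_1,\dots,\gamma_m$. Put
$$N=nm+1,\qquad \gamma=\sum_j\gamma_j,\qquad \lambda_i=-\alpha_i-\beta_i-\gamma,\qquad t=y_1\cdots y_n .$$
Let $Z\subset\mathbb A^n$ be defined by $y_i\ne0,1$ and $t\ne c_j$, with the twist
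$$\Phi=\prod_i y_i^{\alpha_i}(1-y_i)^{\lambda_i}\prod_j(t-c_j)^{\gamma_j}.$$

**Definition 2.1.** The exponents are *non-resonant* if none of the numbers $\alpha_i$, $\beta_i$, $\gamma_j$, $\alpha_i+\beta_l+\gamma$ is an integer.

We assume this throughout, and set $H=H^n(Z,\Phi)$. It has dimension $N$. For $m=1$ its periods are values of ${}_{n+1}F_n$. In general it is the first cohomology of a hypergeometric local system of rank $n$, twisted by a rank one system with $m$ further singular points.

When the exponents lie in $\frac1d\mathbb Z$, let $X\to Z$ be the cover $w^d=\Phi^d$, and let $\overline X$ be any smooth projective compactification. By Proposition 3.2, $H$ is a direct summand of $H^n(\overline X,\mathbb C)$ cut out by an algebraic projector.

### 2.2. Algebraicity of the determinant

A *Fermat line* is a one-dimensional eigenspace of the primitive cohomology of a Fermat hypersurface, see §3.1.

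**Theorem A.** *Let the exponents be non-resonant and lie in $\frac1d\mathbb Z$. There are a product $F$ of Fermat hypersurfaces and a tensor product $J\subset H^*(F)$ of Fermat lines such that*
$$\det H\otimes J\subset H^*(\overline X^N\times F)$$
*is spanned by an algebraic class. If $d\ge3$ or $\sum\lambda_i\in\mathbb Z$, the hypersurfaces can be taken of degree $d$.*

**Remark 2.1.** The proof determines $J$. If the $c_j$ are algebraic, it shows that the determinant of the periods of $\Phi$ is, up to $\overline{\mathbb Q}^\times$,
$$(2\pi i)^{mn(n-1)/2}\ \prod_i\frac{\Gamma(\alpha_i)\Gamma(\beta_i)\prod_j\Gamma(\gamma_j)}{\Gamma(\alpha_i+\beta_i+\gamma)^{N}}\ \prod_{i,l}\Gamma(\alpha_i+\beta_l+\gamma)^m .$$
A formula of this kind already follows from [ST]. What is new is the cycle.

**Corollary 2.1.** *Let $\delta$ be a tensor product of lines $\det H$ as in Theorem A. If $\delta$ lies in the complex span of the Hodge classes, it is spanned by an algebraic class.*

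*Proof.* Theorem A gives a product $J\subset H^*(F)$ of Fermat lines with $\delta\otimes J$ algebraic. The Mumford–Tate group acts on $\delta$ and on $\delta\otimes J$ by powers of the Tate character. It therefore does so on the line $J^-\subset H^*(F)$ dual to $J$.

The Hodge conjecture holds for $F$. When all factors have the same prime degree this is due to Shioda [Sh]. In general it follows from [OAI], since Fermat motives are summands of motives of CM abelian varieties [SK]. So $J^-$ is algebraic. Multiply by it and push forward along $F$. ∎

Now let $d$ be prime. Let $H_{\mathbb Q}\subset H^n(\overline X,\mathbb Q)$ be the Hodge structure whose complexification is the sum of the Galois conjugates of $H$. Put $\theta=\gamma_m+\sum\lambda_i$, and consider two cases:

- **(i)** $d=2$, $n$ is even, $m$ is odd, and all $\alpha_i,\beta_i,\gamma_j$ equal $\frac12$;
- **(ii)** $d\ge7$, $d>N\ge3$, and $\theta\notin\mathbb Z$.

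**Theorem B.** *Assume (i) or (ii), and fix $c_1,\dots,c_{m-1}$. For $c_m$ outside a countable set and for all $k$, every Hodge class in $H_{\mathbb Q}^{\otimes k}$ is algebraic on $\overline X^k$. Consequently every Hodge class on $X^k$ is algebraic. If $n=2$, the Hodge conjecture holds for all powers of the projective surface $\overline X$.*

Only the prime degree case of Corollary 2.1 is used here.

**Remark 2.2.** In case (i) the monodromy group is $O(N)$, so the determinant class cannot be built from diagonals. If moreover $n\ge4$, then $H_{\mathbb Q}$ is not of abelian type. Indeed, the local monodromy at $c_m=0$ has a unipotent block of size $n+1$, so $H^{n,0}\ne0$. Since $N$ is odd, $H^{n/2,n/2}\neq0$. The Lie algebra of the Mumford–Tate group then contains the Hodge type $(n/2,-n/2)$, which is impossible in abelian type [De, §7].

### 2.3. Varieties over finite fields

Let $p$ be an odd prime, $n$ even and $m$ odd. Let $f\in\mathbb F_q[t]$ be monic and separable of degree $m$, with $f(0)f(1)\ne0$. Consider the variety
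$$X_f:\quad w^2=f(y_1\cdots y_n)\prod_i y_i(1-y_i),\qquad w\ne0 .$$
Let $H_f$ be the anti-invariant part of $H^n(X_f\otimes\overline{\mathbb F}_q,\mathbb Q_\ell(n/2))$. It is an orthogonal space of odd dimension $N$. So the number $\rho(f)$ of Frobenius eigenvalues on $H_f$ that are roots of unity is odd, and there is always a Tate class.

**Theorem C.** *If $\rho(f)=1$, the Tate line in $H_f$ is spanned by the class of a cycle of codimension $n/2$ on $X_f\otimes\overline{\mathbb F}_q$. As $q$ runs through the powers of $p$, the proportion of $f$ with $\rho(f)=1$ tends to $1$.*

## 3. Twisted cohomology

### 3.1. Negligible subsets and Fermat lines

**Lemma 3.1.** *Let $\mathbb G_m$ act on a variety $Y$ so that the units in $\Phi$ are homogeneous. If the total weight $s$ of $\Phi$ is not an integer, then $H_c^*(Y,\Phi^{\pm1})=0$.*

*Proof.* The automorphism $(\tau,y)\mapsto(\tau,\tau y)$ of $\mathbb G_m\times Y$ gives
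$$H_c^*(\mathbb G_m)\otimes H_c^*(Y,\Phi^{\pm1})\simeq H_c^*(\mathbb G_m,\tau^{\pm s})\otimes H_c^*(Y,\Phi^{\pm1})=0.\qquad∎$$

Call $Y$ *negligible* if $H_c^*(Y,\Phi^{-1})=0$. This holds if $Y$ has a finite partition into negligible locally closed subsets, or a morphism with negligible fibres. Let $V$ be smooth and $Y\subset V$ closed. Poincaré duality gives two facts:

- If $Y$ is negligible, restriction $H^*(V,\Phi)\to H^*(V\setminus Y,\Phi)$ is an isomorphism.
- If $Y$ is smooth and $V\setminus Y$ is negligible, the Gysin map from $Y$ to $V$ is an isomorphism.

Let $\Sigma_r=\{\rho\in\mathbb G_m^r:\sum\rho_a=1\}$. Suppose that neither $s_1,\dots,s_r$ nor their sum are integers. Then $\prod\rho_a^{s_a}$ has non-trivial monodromy around all $r+1$ boundary hyperplanes of $\Sigma_r\subset\mathbb P^{r-1}$. Its cohomology therefore agrees with its compactly supported cohomology, and is a line $J(s_1,\dots,s_r)$ in degree $r-1$.

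For rational exponents this is a Fermat line, through $\rho_a=z_a^d$. The diagonal of $\Sigma_r$ then gives a non-zero algebraic class in $J(s)\otimes J(-s)$.

### 3.2. The motive of the cover

Let $\mathcal K$ be the local system of $\Phi$, and let $j:Z\hookrightarrow(\mathbb P^1)^n$ be the inclusion. For rational exponents, $\mathcal K$ also denotes the corresponding Artin motive in Voevodsky's category with $\overline{\mathbb Q}$-coefficients. In that case the base field may have any characteristic prime to $d$. We use the six operations of [CD].

**Proposition 3.2.** *The map $j_!\mathcal K\to j_*\mathcal K$ is an isomorphism, for sheaves and for motives. Hence $H_c^*(Z,\Phi)=H^*(Z,\Phi)=H$, and $\dim H=N$. For rational exponents, $H$ is the realization of a direct summand $M$ of the motive of $\overline X$. Up to twist and shift, the dual of $M$ is the motive attached to $\Phi^{-1}$.*

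*Proof.* Suppose that $\mathbb G_m$ acts on an open immersion $j'$, and that a twist $\mathcal K'$ has weight $s\notin\mathbb Z$. Let $G$ be the restriction of $j'_*\mathcal K'$ to the fixed locus. Smooth base change gives $\mathbf 1\boxtimes G\simeq\tau^s\boxtimes G$. Pushing forward along $\mathbb G_m$ gives $G=0$.

We apply this near each boundary point, after dropping from $\Phi$ some factors that are units at that point.

- If $y_i=0$ and $y_l=\infty$, drop $1-y_i$ and $1-y_l^{-1}$. Scale $(y_i,y_l)$ by $(\tau,\tau^{-1})$. The weight is $\alpha_i+\beta_l+\gamma$.
- If $y_i=0$ and no coordinate is $\infty$, drop $1-y_i$ and the $t-c_j$. Scale $y_i$. The weight is $\alpha_i$.
- If $y_l=\infty$ and no coordinate is $0$, argue symmetrically. The weight is $\beta_l$.
- Inside the torus the boundary has normal crossings, because $c_j\ne1$. In étale coordinates, scale the equation of one branch. The weight is some $\lambda_i$ or $\gamma_j$.

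This proves the first claim. As $Z$ is affine, the cohomology is concentrated in degree $n$. By inclusion–exclusion, the locus $\{t=c_j,\ y_i\neq0,1\}$ has Euler characteristic $(-1)^{n-1}n$. So $\chi(Z)=(-1)^nN$. Finally, the map forgetting supports factors through the motive of $\overline X$, and the last claim is Poincaré duality. ∎

### 3.3. Monodromy

Let $c_m$ vary in $S=\mathbb A^1\setminus\{0,1,c_1,\dots,c_{m-1}\}$.

**Lemma 3.3.** *The spaces $H$ form an irreducible local system on $S$. Its local monodromy at $1$ is a pseudo-reflection of determinant $e(\theta)$. Its eigenvalues at $0$ and at the $c_j$ are among $1$, $e(\alpha_i+\gamma_m)$ and $e(\gamma_j+\gamma_m)$.*

*Proof.* The direct image of $\prod y_i^{\alpha_i}(1-y_i)^{\lambda_i}$ under $t$ is a hypergeometric sheaf $E$ of rank $n$, placed in degree $n-1$. Since no $\alpha_i+\beta_l+\gamma$ is an integer, $E$ is an irreducible middle extension on $\mathbb G_m$. At $0$ it has one Jordan block for each distinct $e(\alpha_i)$. At $1$ it has a pseudo-reflection of determinant $e(\sum\lambda_i)$. See [BH] and [Ka1, Chapters 5 and 8].

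Put $\mathcal G=E\otimes\prod_{j<m}(t-c_j)^{\gamma_j}$. By Proposition 3.2, $H$ is the middle convolution of $\mathcal G$ with the character $e(\gamma_m)$. Middle convolution preserves irreducibility. At each finite singular point, with inertia group $I$, it satisfies
$$H/H^I\simeq(\mathcal G/\mathcal G^I)\otimes e(\gamma_m).$$
See [Ka2, §3.3] and [DR]. ∎

Let $G$ be the Zariski closure of the monodromy group. It is generated by the local monodromies at the finite points. We use the following result [Ka1, Theorem 1.4]. An irreducible semisimple Lie subalgebra of $\mathfrak{gl}(H)$ normalized by a pseudo-reflection $g$ is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$, and it is $\mathfrak{sl}$ if $\det g\neq\pm1$.

**Proposition 3.4.**

1. *If $1$ and the $\alpha_i,\beta_i,\gamma_j$ are linearly independent over $\mathbb Q$, then $G\supset SL(H)$.*
2. *In case (i), $G=O(H)$.*
3. *In case (ii), let $H_\nu$ be obtained by multiplying all exponents by $\nu\in(\mathbb Z/d)^\times$. The connected monodromy group of $H_{\mathbb Q}$ is $\prod_{\nu\bmod\pm1}SL(H_\nu)$ over $\mathbb C$.*

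*Proof.* (1) The eigenvalues of each local monodromy generate a torsion-free group, so $G$ is connected. Its derived group is then irreducible, and the quoted theorem applies.

(2) The group $G$ preserves the intersection form. The local monodromy at $1$ is a reflection, and those at $0$ and the $c_j$ are unipotent. So $G^0$ has index two in $G$. As $N$ is odd, $G^0$ is irreducible. The quoted theorem gives $G^0=SO(H)$.

(3) The $d$-th power of each local monodromy lies in $G^0$, and $d$ is a prime greater than $N$. So $G$ cannot permute the summands of a decomposition of $H$ non-trivially, that is, $G$ is primitive.

A finite primitive group contains no pseudo-reflection of order at least $7$, by Blichfeldt's theorem [Bl]. So $G$ is infinite. Since $\det H$ has finite order, $G^0$ is not scalar.

By Clifford theory, $H=A\otimes A'$, where $G^0$ acts irreducibly on $A$ and $G$ acts by tensor products. A pseudo-reflection is not a tensor product of two matrices of size at least two. Hence $\dim A'=1$, and the quoted theorem gives $G^0=SL(H)$. The same holds for each $H_\nu$.

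Suppose that $H_\nu$ is a twist of $H_{\nu'}$ or of its dual $H_{-\nu'}$. Comparing the pseudo-reflections at $1$, with $N\ge3$, gives $\nu=\pm\nu'$. The Goursat–Kolchin–Ribet criterion [Ka1, Proposition 1.8.2] concludes. ∎

## 4. Periodic difference operators

In this section the exponents are arbitrary non-resonant complex numbers.

### 4.1. Operators of order $k$

Consider operators on sequences $\psi=(\psi_i)_{i\in\mathbb Z}$ of the form
$$(D\psi)_i=\sum_{s=0}^k a_{i,s}\psi_{i+s},\qquad a_{i+n,s}=a_{i,s}.$$
For $z\ne0$, such an operator preserves the $n$-dimensional space $V_z=\{\psi:\psi_{i+n}=z\psi_i\}$. Let $\mathrm{Nm}\,D(z)$ be its determinant there. This is a polynomial in $z$ of degree at most $k$. Its constant term is $\prod_i a_{i,0}$, and its coefficient of $z^k$ is $\pm\prod_i a_{i,k}$.

Let $\mathbf 1$ be the constant sequence. Let $B_k$ be the variety of those $D$ with $D\mathbf 1=\mathbf 1$ for which all $a_{i,0}$, $a_{i,k}$ and $\mathrm{Nm}\,D(c_j)$ are non-zero. It is open in $\mathbb A^{nk}$ and carries the twist
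$$\Phi_k(D)=\prod_i a_{i,0}^{\alpha_i}\,a_{i,k}^{\beta_i}\ \prod_j\mathrm{Nm}\,D(c_j)^{\gamma_j}.$$
The variety $B_0$ is a point.

On $Z$ use the coordinates $x_i=y_i/(y_i-1)$, and put
$$(D_x\psi)_i=x_i\psi_i+(1-x_i)\psi_{i+1}.$$
Then $\mathrm{Nm}\,D_x(z)=\prod x_i-z\prod(x_i-1)$. So $x\mapsto D_x$ identifies $(Z,\Phi)$ with $(B_1,\Phi_1)$. For $e\in\mathbb Z$ define
$$\Phi^{(e)}=\prod_i x_i^{\alpha_i}(1-x_i)^{\beta_{i-e}}\prod_j\mathrm{Nm}\,D_x(c_j)^{\gamma_j},\qquad H^{(e)}=H^n(Z,\Phi^{(e)}).$$
These exponents are again non-resonant, and $H^{(0)}=H$.

If $D'$ has order $k-1$, the extreme coefficients of $D'D_x$ are $a'_{i,0}x_i$ and $a'_{i,k-1}(1-x_{i+k-1})$. Therefore
$$\Phi_k(D'D_x)=\Phi_{k-1}(D')\,\Phi^{(k-1)}(x).$$

### 4.2. Splitting off a factor

**Proposition 4.1.** *For $k\ge1$, the multiplication map $B_{k-1}\times Z\to B_k$ induces an injection*
$$H^*(B_k,\Phi_k)\hookrightarrow H^*(B_{k-1},\Phi_{k-1})\otimes H^{(k-1)}.$$

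*Proof.* Let
$$\mathcal F=\{(D,z,[\psi]) : D\in B_k,\ z\in\mathbb G_m,\ [\psi]\in\mathbb P(V_z),\ D\psi=0\}.$$

*Step 1: a proper model.* The extreme coefficients of $\mathrm{Nm}\,D$ are units on $B_k$. So $\mathcal F\to B_k$ is proper and surjective.

At a point of $\mathcal F$, no string $\psi_i,\dots,\psi_{i+k}$ is constant. Otherwise $D\psi=0$ and $D\mathbf 1=\mathbf 1$ would force the constant to be zero, and the recursion $D\psi=0$ would give $\psi=0$. So the equations $(D\psi)_i=0$ and $(D\mathbf 1)_i=1$ are independent linear conditions on the $i$-th row of $D$.

It follows that $\mathcal F$ is smooth over $\mathbb G_m\times\mathbb P^{n-1}$, and has pure dimension $nk=\dim B_k$. Pull-back $H^*(B_k,\Phi_k)\to H^*(\mathcal F,\Phi_k)$ is thus injective, since composing with push-forward gives multiplication by the degree.

*Step 2: the open part.* Let $\mathcal F^\circ$ be the open set where $\psi_i\ne0$ and $\psi_i\ne\psi_{i+1}$ for all $i$. There is then a unique $x$ with $D_x\psi=0$, given by $y_i=\psi_{i+1}/\psi_i$. Euclidean division gives $D=D'D_x+R$ with $R$ of order zero. From $R\psi=0$ we get $R=0$. Also $D'\mathbf 1=D'D_x\mathbf 1=\mathbf 1$. Hence $\mathcal F^\circ\simeq B_{k-1}\times Z$.

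*Step 3: the complement is negligible.* It suffices to treat the fibre over a pair $(z,[\psi])$ for which some $\psi_i$ vanishes or some $\psi_i$ equals $\psi_{i+1}$.

Let $\psi^\perp$ be the space of finite linear combinations of the evaluations $\mathrm{ev}_l$ that kill $\psi$. We define a basis $(\ell_l)_{l\in\mathbb Z}$ of it, and a map $r:\mathbb Z\to\mathbb Z$.

- If $\psi_l=0$, put $r(l)=l$ and $\ell_l=\mathrm{ev}_l$.
- If $\psi_l\ne0$, let $r(l)$ be the next index where $\psi$ is non-zero, and put $\ell_l=\mathrm{ev}_l-(\psi_l/\psi_{r(l)})\,\mathrm{ev}_{r(l)}$.

The map $r$ is a bijection, and everything commutes with translation by $n$. The support of $\ell_l$ has left end $l$ and right end $r(l)$.

We can arrange that $\ell_p(\mathbf 1)=0$ for some $p$. If $\psi$ has no zeros, take $p$ with $\psi_p=\psi_{p+1}$. Otherwise choose $p<h<r(p)$, so that $\psi_h=0$. Replace $\ell_p$ by $\ell_p-\ell_p(\mathbf 1)\,\mathrm{ev}_h$, and do the same for its translates by multiples of $n$. This leaves the ends of the supports unchanged.

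The $i$-th row of $D$ lies in $\psi^\perp$, so it equals $\sum_l b_{il}\ell_l$. The left ends of the $\ell_l$ are distinct, and so are the right ends. Hence the row is supported in $[i,i+k]$ exactly when $b_{il}=0$ unless $i\le l$ and $r(l)\le i+k$. In that case $a_{i,0}=b_{ii}$, and $a_{i,k}$ is a fixed non-zero multiple of $b_{i,r^{-1}(i+k)}$.

Let $\tau\in\mathbb G_m$ act by multiplying $b_{il}$ by $\tau$ whenever $l\equiv p \bmod n$. This preserves the order of $D$ and the equation $D\psi=0$. It preserves $D\mathbf 1$ because $\ell_p(\mathbf 1)=0$.

The action multiplies $a_{p,0}$ and $a_{r(p)-k,k}$ by $\tau$, and fixes the other extreme coefficients. It also multiplies $\mathrm{Nm}\,D$ by $\tau$. Indeed, $D$ is the product of the periodic operators $(b_{il})$ and $(\ell_l)$, and we have scaled one column of the first. So $\Phi_k$ has weight
$$\alpha_p+\beta_{r(p)-k}+\gamma\notin\mathbb Z,$$
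and Lemma 3.1 applies.

By Step 3, restriction from $\mathcal F$ to $\mathcal F^\circ$ is an isomorphism on cohomology. With Steps 1 and 2, this proves the proposition. ∎

Iterating, the product map $\mu:Z^N\to B_N$ gives an injection
$$\mu^*:H^*(B_N,\Phi_N)\hookrightarrow H^{(0)}\otimes\dots\otimes H^{(N-1)}.\tag{4.1}$$

### 4.3. Operators of order $N$

**Proposition 4.2.** *There are a smooth closed subvariety $\iota:C\hookrightarrow B_N$ of codimension $mn(n-1)/2$ and a trivial affine bundle $\pi:C\to(\Sigma_{m+2})^n$ such that $\iota_*\pi^*$ is an isomorphism*
$$J_B:=\bigotimes_{i} J(\alpha_i,\beta_i,\gamma_1,\dots,\gamma_m)\ \xrightarrow{\ \sim\ }\ H^*(B_N,\Phi_N).$$

*Proof.* Attach to the $i$-th row of $D$ the polynomial $g_i(\zeta)=\sum_s a_{i,s}\zeta^s$. Let $Q(\zeta)=\prod_j(\zeta^n-c_j)$, which has $N-1$ simple roots. The coefficients $a_{i,0}$, $a_{i,N}$ and the values of $g_i$ at these roots form a system of coordinates for the row. Partial fractions give
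$$g_i(1)=\frac{Q(1)}{Q(0)}a_{i,0}+Q(1)\,a_{i,N}+\sum_{Q(\zeta)=0}w_\zeta\, g_i(\zeta),\qquad w_\zeta=\frac{Q(1)}{\zeta(1-\zeta)Q'(\zeta)}\ne0.$$
Call the first two terms $u_i$ and $v_i$. Define $n\times n$ matrices $A_1,\dots,A_m$ by
$$(A_j)_{il}=\sum_{\zeta^n=c_j}w_\zeta\,\zeta^{i-l}g_i(\zeta).$$

The sequences $\psi^\zeta=(\zeta^i)_i$ with $\zeta^n=c_j$ form a basis of $V_{c_j}$, and $(D\psi^\zeta)_i=\zeta^ig_i(\zeta)$. The matrix $(w_\zeta\zeta^{-l})_{\zeta,l}$ is invertible by Vandermonde. So $(u,v,A_1,\dots,A_m)$ are linear coordinates on the operators of order at most $N$. Moreover $\det A_j$ is a non-zero constant times $\mathrm{Nm}\,D(c_j)$. Thus
$$B_N=\Big\{(u,v,A)\in\mathbb G_m^{2n}\times GL_n^m:\ u_i+v_i+\sum_j(A_j)_{ii}=1\text{ for all }i\Big\},$$
with the twist $\prod u_i^{\alpha_i}v_i^{\beta_i}\prod(\det A_j)^{\gamma_j}$.

Let $C$ be the locus where all $A_j$ are upper triangular, and let $\pi$ forget the entries above the diagonal. It remains to show that $B_N\setminus C$ is negligible.

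Partition it according to three indices: the first $j$ for which $A_j$ is not upper triangular, the last row $b$ of $A_j$ with a non-zero entry left of the diagonal, and the first column $a<b$ containing such an entry in that row. On this piece, let $\tau$ multiply $u_a$ by $\tau$ and add
$$\frac{(1-\tau)u_a}{(A_j)_{ba}}\cdot(\text{row } b)$$
to row $a$ of $A_j$. This is an action of $\mathbb G_m$. It preserves the piece, the $n$ equations and $\det A_j$. The twist has weight $\alpha_a\notin\mathbb Z$, so Lemma 3.1 applies. ∎

## 5. Proof of Theorem A

By (4.1) and Proposition 4.2, the line $J_B$ embeds in $\bigotimes_eH^{(e)}$. We identify the factors with one another, and then show that the image is the determinant.

### 5.1. Permuting the exponents

Choose $\kappa$ such that neither $\kappa$ nor $\kappa-\sum\lambda_i$ is an integer. Let $W$ be the hyperplane $\rho_0+\sum u_i+\sum v_i=1$ in $\mathbb A^{2n+1}$, minus the zeros of the factors of
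$$\Psi=\rho_0^{\kappa}\prod_i u_i^{\alpha_i}v_i^{\beta_i}\prod_j\Big(\prod_i u_i-c_j\prod_i(-v_i)\Big)^{\gamma_j}.$$
For each $e$, the formulas $u_i=\rho_ix_i$ and $v_{i-e}=\rho_i(1-x_i)$ define an open immersion $Z\times\Sigma_{n+1}\hookrightarrow W$. It pulls $\Psi$ back to
$$\Phi^{(e)}\cdot\rho_0^\kappa\prod_i\rho_i^{\alpha_i+\beta_{i-e}+\gamma}.$$
Let $J_e$ be the line attached in §3.1 to these exponents on $\Sigma_{n+1}$.

**Lemma 5.1.** *Restriction is an isomorphism $H^*(W,\Psi)\simeq H^{(e)}\otimes J_e$.*

*Proof.* The complement of the image is the union of the loci $u_i+v_{i-e}=0$. Partition it according to the first such $i$, and scale the pair $(u_i,v_{i-e})$. The weight is $\alpha_i+\beta_{i-e}+\gamma\notin\mathbb Z$. ∎

We obtain isomorphisms $H^{(e)}\otimes J_e\simeq H\otimes J_0$. As the $J_e$ are lines, they turn the image of $\mu^*$ into a well defined line $L\subset H^{\otimes N}$.

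### 5.2. Antisymmetry

**Lemma 5.2.** *We have $L=\det H$.*

*Proof.* All our constructions can be made in families as $c_m$ varies in $S$. The cohomology groups involved form local systems, by Lemma 3.3, Lemma 5.1 and the coordinates of Proposition 4.2. So $L$ is stable under monodromy. For exponents as in Proposition 3.4(1), $L$ is therefore stable under $SL(H)$. The only such line in $H^{\otimes N}$ is $\det H$.

Now fix the $c_j$ and let the exponents vary. The numbers $e(\alpha_i),e(\beta_i),e(\gamma_j),e(\kappa)$ range over a dense open subset $T$ of a torus. The cohomology of each of our varieties, with coefficients in the universal local system, is a perfect complex on $T$.

For $Z$, $B_N$, $W$ and $\Sigma_{n+1}$, the fibres of this complex are concentrated in one degree. These complexes are thus vector bundles, and their formation commutes with passing to fibres. Hence $L$ is a line subbundle of $H^{\otimes N}$ over $T$. It equals $\det H$ on a dense subset, and so everywhere. ∎

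### 5.3. End of the proof

Let the exponents lie in $\frac1d\mathbb Z$ and take $\kappa$ rational. If $d\ge3$ or $\sum\lambda_i\in\mathbb Z$, we can take $\kappa\in\frac1d\mathbb Z$. A superscript minus will denote the Fermat line with opposite exponents.

Start from the non-zero algebraic class of the diagonal in $J_B\otimes J_B^-$. Apply $\mu^*\iota_*\pi^*$ to the first factor. By Proposition 4.2 and (4.1), we get a non-zero algebraic class in $\bigotimes_eH^{(e)}\otimes J_B^-$. Multiplying by the diagonal classes in $J_e\otimes J_e^-$ gives one in
$$\bigotimes_{e=0}^{N-1}\big(H^{(e)}\otimes J_e\big)\otimes\bigotimes_{e=0}^{N-1}J_e^-\otimes J_B^-.$$

Take the closure of this cycle along the $N$ open immersions into $W$. Then restrict it along the immersion with $e=0$ in every factor. By Lemma 5.1, the result is a non-zero algebraic class. By Lemma 5.2, it spans $\det H\otimes J$, where
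$$J=J_0^{\otimes N}\otimes\bigotimes_{e=0}^{N-1}J_e^-\otimes J_B^-.$$

This class lives on an open subset of $\overline X^N\times F$, for a product $F$ of Fermat hypersurfaces. Take closures once more, and apply the algebraic projectors onto $H$ and onto the Fermat lines. This proves Theorem A. ∎

The formula in Remark 2.1 follows from this expression for $J$, since $J(s_1,\dots,s_r)$ has period $\prod\Gamma(s_a)/\Gamma(\sum s_a)$.

## 6. Proof of Theorems B and C

### 6.1. Proof of Theorem B

For $c_m$ outside a countable set, the Mumford–Tate group of $H_{\mathbb Q}$ contains the connected monodromy group [De, Proposition 7.5]. By Proposition 3.4, the latter is $SO(H)$ in case (i) and $\prod SL(H_\nu)$ in case (ii).

By classical invariant theory, its invariants in $H_{\mathbb Q}^{\otimes k}\otimes\mathbb C$ are spanned by products, in any order, of two kinds of tensors:

- the duality tensors in $H_\nu\otimes H_{-\nu}$;
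- generators of the lines $\det H_\nu$.

The duality tensors are projections of the diagonal of $\overline X$, so they are algebraic. Each product is an eigenvector of the Mumford–Tate group. A Hodge class is therefore a combination of products that themselves lie in the complex span of the Hodge classes.

In such a product, the determinant factors together satisfy the hypothesis of Corollary 2.1, with Fermat hypersurfaces of prime degree $d$. So the product is algebraic. A rational class in the complex span of cycle classes lies in their rational span, and the first assertion follows.

We have $H^*(X,\mathbb Q)=H^*(Z,\mathbb Q)\oplus H_{\mathbb Q}$. Since $Z$ is open in $\mathbb A^n$, the group $H^i(Z)$ has weights greater than $i$ for $i>0$. So all Hodge classes on $X^k$ come from tensor powers of $H_{\mathbb Q}$.

If $n=2$, the same remark shows that $H^1(\overline X)=0$. It also shows that $H^2(\overline X)$ is the sum of $H_{\mathbb Q}$ and the span of the boundary curves. This gives the last assertion. ∎

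### 6.2. Proof of Theorem C

Lift $f$ to a monic polynomial over the Witt vectors. The generic fibre is as in case (i). The Fermat lines in Theorem A then belong to even-dimensional quadrics, so they are algebraic. Hence the determinant is algebraic on the geometric generic fibre.

Let $\mathcal O$ be the ring of integers of an algebraic closure of the fraction field, with generic point $\eta$ and closed point $s$. Since $Z_{\mathcal O}$ is smooth, there is a specialization map
$$H^n(Z_\eta,\Phi)=H^n(Z_{\mathcal O},\Phi)\to H^n(Z_s,\Phi).$$
The isomorphism $H_c^n(Z_s,\Phi)\to H^n(Z_s,\Phi)$ of Proposition 3.2 factors through it. Both sides have dimension $N$, as the twist has order prime to $p$. So the specialization map is bijective. It is compatible with products and cycle classes, and therefore $\det H_f$ is algebraic.

Let $\varphi\in O(H_f)$ be the Frobenius. By Proposition 3.2, the motive $M$ is self-dual up to twist and shift. So the bilinear form $\langle\varphi u,v\rangle$ is the realization of a morphism of motives. Contracting the determinant class against $(N-1)/2$ copies of this form gives an algebraic class $\xi\in H_f$.

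Only the alternating part of the form contributes to $\xi$. It is $\frac12\langle(\varphi-\varphi^{-1})u,v\rangle$, and its radical is $\ker(\varphi^2-1)$. If $\rho(f)=1$, this radical is the Tate line. The alternating form then has rank $N-1$, so $\xi$ is non-zero and spans the radical. This proves the first assertion.

For the second, the spaces $H_f$ form a lisse orthogonal sheaf of weight zero on a dense open subset of the space of polynomials $f$. Restrict it to a general line $f=f_0\cdot(t-c)$. Lemma 3.3 and Proposition 3.4(2) hold there with the same proofs, since [Ka1] and [Ka2] apply to tame $\ell$-adic sheaves. So the geometric and arithmetic monodromy groups are both $O(N)$. By Deligne's theorem [KS, Theorem 9.2.6], the Frobenius classes equidistribute in the compact orthogonal group as $q\to\infty$.

By the trace formula, the characteristic polynomial of $\varphi$ has rational coefficients. So the roots of unity among its eigenvalues have order dividing an integer $R$ that depends only on $N$. The set of $g\in O(N)$ with $\dim\ker(g^R-1)>1$ is closed and has measure zero. This completes the proof. ∎
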